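# Instance optimality of hp- and h-adaptive finite element methods in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an instance optimal hp-adaptive finite element method on conforming simplicial meshes in any dimension $d\ge2$. Every space on which it solves the equation is, up to a constant factor, as small as the best hp space of comparable accuracy. The work per step is polynomial in that size. The proof uses a degree-robust saturation theorem on simplices of any dimension and a maximum-flow algorithm that finds near-best conforming hp-meshes.

We also prove that the standard h-adaptive method with Dörfler marking is instance optimal, in every dimension and for every bulk parameter. The same holds for maximum marking with interior-node refinement, and for the adaptive Fourier–Galerkin method. These methods therefore need no coarsening, whereas we show that hp methods do.

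## 1. Introduction

Canuto, Nochetto and Verani [CNV] studied adaptive Fourier–Galerkin methods as a first step towards a theory of hp-adaptivity. They observed that the usual proof of optimal algebraic rates fails for exponential rates, and they added coarsening to repair it. The strongest form of the underlying question asks for *instance optimality*: does an adaptive method compete with the best discretization, for each individual solution and each tolerance? We answer this for the hp, h and Fourier methods.

### 1.1 Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz polyhedron with a conforming simplicial triangulation $\mathcal T_0$. Let $A$ be symmetric, positive definite and constant on each element of $\mathcal T_0$. For $f\in L^2(\Omega)$, let $u\in H^1_0(\Omega)$ solve
$$a(u,v):=\int_\Omega A\nabla u\cdot\nabla v=\int_\Omega fv\qquad\text{for all }v\in H^1_0(\Omega).$$
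We write $\|\cdot\|_a$ for the energy norm and $\|\cdot\|_S$ for the $L^2(S)$ norm, omitting $S$ when it is the whole domain.

A *mesh* is a conforming triangulation obtained from $\mathcal T_0$ by newest vertex (Maubach–Traxler) bisection. We assume the matching condition of [St08] on $\mathcal T_0$, which can be arranged by an initial subdivision.

An *hp-mesh* $\mathcal D=(\mathcal T,p)$ is a mesh with arbitrary degrees $p_K\ge1$. Put
$$V(\mathcal D)=\{v\in H_0^1(\Omega):v|_K\in\mathbb P_{p_K}\text{ for }K\in\mathcal T\},\qquad|\mathcal D|=\sum_{K\in\mathcal T}p_K^d .$$
The size $|\mathcal D|$ is equivalent to $\dim V(\mathcal D)+\#\mathcal T$. Let $u_{\mathcal D}\in V(\mathcal D)$ be the Galerkin solution and $h_K=|K|^{1/d}$. The usual total error is given by
$$\mathcal E(\mathcal D)^2=\|u-u_{\mathcal D}\|_a^2+\sum_{K\in\mathcal T}\operatorname{osc}(K,p_K)^2,\qquad\operatorname{osc}(K,p)=\frac{h_K}{p}\min_{q\in\mathbb P_{p-1}}\|f-q\|_K .$$
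The benchmark is
$$N(\varepsilon)=\min\{|\mathcal D|:\mathcal E(\mathcal D)\le\varepsilon\}.$$
Operations are counted in exact real arithmetic. The integrals $\int_Kf^2$ and $\int_Kfx^\alpha$ are assumed to be available at unit cost.

### 1.2 The hp method

Fix a positive $\varepsilon_0\ge\mathcal E(\mathcal T_0,1)$, for instance a suitable multiple of $\|f\|$, and let $\varepsilon_k=2^{-k}\varepsilon_0$.

**Theorem 1.** *There are $c,C>0$ depending only on $\mathcal T_0$ and $A$, and an exponent $\gamma=\gamma(d)$, with the following property. For every $f$, the algorithm of Section 5 produces hp-meshes $\mathcal D_k$ with*
$$\mathcal E(\mathcal D_k)\le\varepsilon_k,\qquad|\mathcal D_k|\le C\,N(c\,\varepsilon_k).$$
*Step $k$ solves a single Galerkin problem, on $\mathcal D_k$, and takes at most $C\,N(c\,\varepsilon_k)^\gamma$ operations.*

In particular, suppose $N(\varepsilon)=O(|\log\varepsilon|^s)$. Then $\mathcal E(\mathcal D_k)=O(\exp(-b|\mathcal D_k|^{1/s}))$ for some $b>0$, and accuracy $\varepsilon$ is reached in $O(|\log\varepsilon|^{s\gamma+1})$ operations. The classical example is the Poisson problem on a polygon with analytic data, where $s=3$ [GB, FS]. The algorithm is given no information about the singularities.

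The best previous result is due to Canuto, Nochetto, Stevenson and Verani [CNSV1], building on Binev's hp tree algorithm [Bi]. Their theory is complete for $d=1$. For $d=2$ they prove instance optimality of auxiliary *nonconforming* partitions. As they point out, this does not bound the conforming spaces on which the equation is solved, because conforming closure can enlarge an hp-partition by an unbounded factor. Their error reduction also depends on the degree, and $d\ge3$ is not covered.

Theorem 1 rests on two further new results. For a degree distribution $p$ and an integer $L$, let
$$p^\sharp_K=L\max\{p_{K'}:K'\in\mathcal T,\ K'\cap K\neq\emptyset\}.$$

**Theorem 2 (saturation).** *Let $\mathcal T$ be any conforming simplicial triangulation of $\Omega$ on whose elements $A$ is constant. There are $L\in\mathbb N$ and $\rho<1$, depending only on $\Omega$, $A$ and the shape regularity of $\mathcal T$, such that*
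$$\|u-u_{(\mathcal T,p^\sharp)}\|_a\le\rho\,\|u-u_{(\mathcal T,p)}\|_a$$
*for every degree distribution $p$ and every $f$ with $f|_K\in\mathbb P_{p_K}$ for all $K$.*

Degree-robust saturation was raised as a problem in [CNSV2]. It was proved on a square in [CNSV3], on rectangular meshes in [We], and recently on triangular meshes by Ding and Li [DL]. For $d=2$ the result of [DL] allows any enrichment factor above one, which is sharper than ours. Theorem 2 is new for $d\ge3$.

**Theorem 3 (near-best conforming hp-meshes).** *Let $e(K,p)\ge0$ be arbitrary numbers, indexed by all bisection simplices $K$ and all $p\ge1$. Put $e(\mathcal D)=\sum_{K\in\mathcal T}e(K,p_K)$. Let $\varepsilon>0$ and assume that $N_*=\min\{|\mathcal D|:e(\mathcal D)\le\varepsilon^2\}$ exists. The algorithm $\mathrm{NEARBEST}(e,\varepsilon)$ of Section 4 returns an hp-mesh with*
$$e(\mathcal D)\le3\varepsilon^2,\qquad|\mathcal D|\le6N_* .$$
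*It uses $O(N_*^2)$ operations and $O(N_*^{1+1/d})$ values $e(K,p)$, all with $p^d\le2N_*$.*

Near-best algorithms were known for nonconforming hp-partitions [Bi] and for conforming meshes of fixed degree [BFV].

### 1.3 Methods without coarsening

Now fix one degree $p$ and write $V_{\mathcal T}$, $u_{\mathcal T}$ and $\mathcal E(\mathcal T)$. The residual indicators of $v\in V_{\mathcal T}$ are
$$\eta(v;K)^2=h_K^2\|f+\operatorname{div}A\nabla v\|_K^2+h_K\|[A\nabla v\cdot n]\|_{\partial K\cap\Omega}^2 .$$
For $\mathcal S\subset\mathcal T$ put $\eta_{\mathcal T}(\mathcal S)^2=\sum_{K\in\mathcal S}\eta(u_{\mathcal T};K)^2$, and let $\eta_{\mathcal T}=\eta_{\mathcal T}(\mathcal T)$.

The standard adaptive loop solves on $\mathcal T_k$, marks a set $\mathcal M_k\subset\mathcal T_k$, refines, and takes the conforming closure. Writing $\eta_k=\eta_{\mathcal T_k}$, we consider both classical versions.

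**(D)** For a fixed $\theta\in(0,1)$, the set $\mathcal M_k$ satisfies $\eta_k(\mathcal M_k)\ge\theta\eta_k$ and has minimal cardinality up to a fixed factor. Marked elements are bisected once.

**(M)** For a fixed $\mu\in(0,1]$, the set $\mathcal M_k$ consists of the elements with $\eta_k(K)\ge\mu\max_{K'}\eta_k(K')$. Marked elements and their facet neighbours are bisected a fixed number of times, enough to create a vertex inside each of them and inside each of their facets.

**Theorem 4.** *For (D) and for (M) there are $c,C>0$, independent of $f$, with the following property. If $\mathcal E(\mathcal T_k)>0$, then every mesh $\mathcal T$ with $\mathcal E(\mathcal T)\le c\,\mathcal E(\mathcal T_k)$ satisfies*
$$\#\mathcal T_{k+1}-\#\mathcal T_0\le C\,(\#\mathcal T-\#\mathcal T_0).$$

To my knowledge, instance optimality without coarsening was known only for $d=2$ and a modified maximum strategy. This is due to Diening, Kreuzer and Stevenson [DKS], with higher degrees in [IP]. For the standard markings, only optimal algebraic rates were known. They were proved for (D) with small $\theta$ in [St07, CKNS], for (D) with all $\theta$ by Diening and Storn [DS], and for (M) by Li [Li].

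Next consider the problem $-\operatorname{div}(\nu\nabla u)+\sigma u=f$ on the $d$-torus, with $f\in H^{-1}$. The algorithm ADFOUR of [CNV] starts from the frequency set $\Lambda_0=\emptyset$. It computes the Galerkin solution $u_k$ on $\Lambda_k$. It then adds a smallest set of frequencies carrying the fraction $\theta$ of the $H^{-1}$ norm of the residual. Let $E_N(u)$ be the error of best $N$-term Fourier approximation in $H^1$.

**Theorem 5.** *Let $\nu,\sigma$ be continuous and positive, and let $\theta\in(0,1)$. There are $c,C>0$, independent of $f$, such that $|\Lambda_{k+1}|\le CN$ whenever $u_k\ne u$ and $E_N(u)\le c\|u-u_k\|_{H^1}$.*

So ADFOUR without coarsening reproduces every rate $\exp(-bN^t)$, with the same $t$ and with $b$ multiplied by a constant. For hp methods the situation is different, as anticipated in [CNSV1].

**Proposition 6.** *Let $\mathcal T_0$ be the Kuhn triangulation of $(0,1)^d$ and $A=I$. For every $C\ge1$ there is an $f\in L^2(\Omega)$ with the following property. No sequence of hp-meshes produced only by bisecting elements and raising degrees contains, for every $\varepsilon>0$, a member with $\mathcal E(\mathcal D)\le\varepsilon$ and $|\mathcal D|\le CN(\varepsilon/C)$.*

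**Scope.** The finite element results compare with bisection meshes, so anisotropic refinement is not covered. The work bound in Theorem 1 is polynomial, not linear, and we have not optimized constants.

**Notation.** Simplices are closed, and two sets *touch* if they intersect. For a vertex $z$, the hat function is $\phi_z$ and its support is $\omega_z$. Constants in $\lesssim$ and $\simeq$ never depend on $f$ or on the particular mesh. They are independent of the degrees, except in Section 6.

## 2. Bisection meshes

Let $\mathfrak K$ be the set of all descendants of elements of $\mathcal T_0$, including those elements. Let $\operatorname{gen}K$ be the generation of $K$, and let $\mathcal U_g$ be the set of simplices of generation $g$. We use the following facts from [St08]; see [BDD] for $d=2$.

* **(B1)** $\mathfrak K$ is shape regular, and $h_K\simeq2^{-\operatorname{gen}K/d}$.
* **(B2)** Every $\mathcal U_g$ is conforming.
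* **(B3)** The loops (D) and (M) satisfy $\#\mathcal T_{n+1}-\#\mathcal T_0\lesssim\sum_{k\le n}\#\mathcal M_k$.

Shape regularity and the Lipschitz property have the usual consequences in every mesh. Each element touches boundedly many others. Touching elements differ in generation by at most a constant $g_0$. Elements $K,K'$ that do not touch satisfy $\operatorname{dist}(K,K')\gtrsim h_K$. The elements containing a point are connected through facets containing that point. The scaled Poincaré and Friedrichs inequalities hold uniformly on vertex patches.

A mesh $\mathcal T$ is determined by the set $X(\mathcal T)\subset\mathfrak K$ of simplices bisected to create it, and $\#X(\mathcal T)=\#\mathcal T-\#\mathcal T_0$. Write $K\to K'$ if $K'$ is the parent of $K$, or if $K'$ has the same generation as $K$ and contains the refinement edge of $K$. Call $X\subset\mathfrak K$ *closed* if $K\in X$ and $K\to K'$ imply $K'\in X$.

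**Lemma 2.1.** *A finite set $X\subset\mathfrak K$ equals $X(\mathcal T)$ for a mesh $\mathcal T$ if and only if it is closed.*

*Proof.* Let $E$ be the refinement edge of $K\in\mathcal U_g$. Every $K'\in\mathcal U_g$ containing $E$ also has refinement edge $E$. Otherwise $E$ would be an edge of a child of $K'$, and its midpoint would be a hanging vertex of $\mathcal U_{g+1}$. So $\mathcal U_g$ splits into groups, each consisting of all its simplices around one refinement edge.

Let $\mathcal T$ be a mesh and $K\in X(\mathcal T)$. The parent of $K$, if any, lies in $X(\mathcal T)$. The midpoint of $E$ is a vertex of $\mathcal T$, so no element of $\mathcal T$ contains $E$. Hence the whole group of $K$ lies in $X(\mathcal T)$.

Conversely, a closed set is a union of groups. Bisect these groups in order of increasing generation. When a group is reached, all its members belong to the current mesh. They cover a neighbourhood in $\overline\Omega$ of the midpoint of their common edge. Bisecting all of them therefore preserves conformity. ∎

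Thus the sets $X(\mathcal T)$ are closed under union and intersection. Suppose $K''$ can be reached from $K'$ along arrows. A shortest such path contains at most two simplices of each generation, and summing their diameters gives
$$\operatorname{gen}K''\le\operatorname{gen}K',\qquad\operatorname{dist}(K',K'')\lesssim h_{K''}.\tag{2.1}$$

**Lemma 2.2.** *For each $j$ there is a $C_j$ such that every mesh $\mathcal T$ has a conforming refinement whose elements lie between $j$ and $C_j$ generations below their ancestors in $\mathcal T$.*

*Proof.* Add to $X(\mathcal T)$ the simplices lying $0,\dots,j-1$ generations below an element of $\mathcal T$, and everything reachable from them. The result is finite and closed.

Let an added simplex $K''\subset K_2\in\mathcal T$ be reachable from such a simplex $K'\subset K_1\in\mathcal T$. If $K_1$ and $K_2$ touch, (2.1) gives $\operatorname{gen}K''<\operatorname{gen}K_2+g_0+j$. Otherwise $h_{K_2}\lesssim\operatorname{dist}(K_1,K_2)\lesssim h_{K''}$. In both cases $\operatorname{gen}K''-\operatorname{gen}K_2$ is bounded. ∎

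## 3. Saturation: proof of Theorem 2

We must replace a test function by a piecewise polynomial on which the residual takes nearly the same value. Around each vertex we extend the simplices to cubes, where tensor products are available. A polynomial cutoff makes the contribution from outside the simplices exponentially small.

### 3.1 Two one-dimensional constructions

The first construction is a de la Vallée Poussin mean with corrected endpoint values. A similar operator appears in [DL].

**Lemma 3.1.** *For $n\ge1$ there is a linear map $\Pi:H^1(0,1)\to\mathbb P_{3n}$ that preserves both endpoint values and all moments against $\mathbb P_n$, and satisfies*
$$\|(\Pi g)'\|\lesssim\|g'\|,\qquad\|\Pi g\|\lesssim\|g\|+n^{-2}\|g'\| .$$

*Proof.* We work on $(-1,1)$ with the Legendre polynomials $P_k$. By density we may take $g$ to be a polynomial. Write $g=\sum a_kP_k$ and $g'=\sum(2j+1)c_jP_j$. Then $a_k=c_{k-1}-c_{k+1}$ for $k\ge1$, and $\|g'\|^2=2\sum(2j+1)c_j^2$.

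Let $s_k=1$ for $k\le n$ and $s_k=0$ for $k\ge2n$, with $s_k$ linear in between. Put $Sg=\sum s_ka_kP_k$, so that $\|Sg\|\le\|g\|$. Summation by parts gives $(Sg)'=\sum_{j<2n}(2j+1)\tilde c_jP_j$, with
$$\tilde c_j=s_{j+1}c_j+\sum_{i=j+2,j+4,\dots}(s_{i+1}-s_{i-1})c_i ,$$
and also
$$(g-Sg)(\pm1)=\sum_i(\pm1)^{i+1}(s_{i-1}-s_{i+1})c_i .$$
Both sums over $i$ are bounded by $\frac2n\sum_{i=n}^{2n}|c_i|\lesssim\|g'\|/n$. Hence $\|(Sg)'\|\lesssim\|g'\|$ and $|(g-Sg)(\pm1)|\lesssim\|g'\|/n$.

Let $\psi_\pm=\frac1{2n}\sum_{k=n+1}^{3n}(\pm1)^kP_k$. This polynomial is orthogonal to $\mathbb P_n$, equals $1$ at $\pm1$, and vanishes at $\mp1$. We have $\|\psi_\pm\|\lesssim1/n$, so $\|\psi_\pm'\|\lesssim n$ by the $L^2$ Markov inequality. The map $\Pi g=Sg+\sum_\pm(g-Sg)(\pm1)\psi_\pm$ has all the stated properties. ∎

For the cutoff, put $\tau=1/(2d+2)$. Let $g(t)$ equal $0$ for $t\le\tau/4$ and $1$ for $t\ge\tau/2$, and be linear in between. Let $B_mg$ be its Bernstein polynomial of degree $m$ on $[1-d,1]$, and put $\chi_m(t)=t\,B_mg(t)$.

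Bernstein polynomials preserve bounds and Lipschitz constants. Hoeffding's inequality for the binomial distribution gives $|B_mg-g|\le e^{-c_0m}$ on $[1-d,0]\cup[\tau,1]$, with $c_0=c_0(d)>0$. So for all $m\ge m_0(d)$,
$$\begin{gathered}\chi_m(0)=0,\qquad|\chi_m|+|\chi_m'|\lesssim1\ \text{ on }[1-d,1],\\ \chi_m\ge\tau/2\ \text{ on }[\tau,1],\qquad|\chi_m|\lesssim e^{-c_0m}\ \text{ on }[1-d,0].\end{gathered}\tag{3.1}$$

### 3.2 One vertex patch

Fix a vertex $z$ and scale $\omega_z$ to unit diameter. Let $H_z$ be the space of functions in $H^1_0(\Omega)$ that vanish outside $\omega_z$. Consider
$$R(v)=\sum_{K\ni z}\int_Kr_Kv+\sum_{F\ni z}\int_Fj_Fv,$$
where $F$ runs over interior facets and $r_K,j_F$ are polynomials of degree at most $p$. Let $\|R\|_z=\sup_{v\in H_z}R(v)/\|\nabla v\|$.

We use two standard estimates for $q\in\mathbb P_p$ on a shape regular simplex $S$ of unit size:
$$\|\nabla q\|_S\lesssim p^2\|q\|_S,\qquad|q(x)|\le C^p\|q\|_S.\tag{3.2}$$
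In the second, $x$ is any point of the affine hull of $S$ at bounded distance from $S$. Both follow from the one-dimensional estimates, since $S$ is a finite union of parallelepipeds.

**Lemma 3.2.** $\|r_K\|_K\lesssim p^2\|R\|_z$ *and* $\|j_F\|_F\lesssim p\|R\|_z$.

*Proof.* Let $S_t$ be the part of $S$ within distance $t$ of its relative boundary. Apply the multiplicative trace inequality on homothetic copies of $S$ and integrate. For small $t$ this gives
$$\|q\|_{S_{2t}}^2\lesssim t\|q\|_S\|q\|_{H^1(S)}\lesssim tp^2\|q\|_S^2 .$$
Take $t=c_1p^{-2}$ with $c_1$ small. Let $0\le b\le1$ vanish on $S_t$, equal $1$ outside $S_{2t}$, and satisfy $|\nabla b|\le1/t$. Then
$$\int_Sbq^2\ge\tfrac12\|q\|_S^2,\qquad\|\nabla(bq)\|_S\lesssim p^2\|q\|_S .$$
Taking $S=K$ and testing $R$ with $br_K$ gives the first bound.

For the second, take $S=F$ and use orthogonal coordinates $(x',x_d)$ with $F\subset\{x_d=0\}$. Let $v=(bj_F)(x')\,(1-|x_d|/(c_2t))_+$. For small $c_2$, this function is supported in the two elements adjacent to $F$. It satisfies $\|v\|\lesssim p^{-1}\|j_F\|_F$ and $\|\nabla v\|\lesssim p\|j_F\|_F$. Therefore
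$$\tfrac12\|j_F\|_F^2\le R(v)-\sum_K\int_Kr_Kv\lesssim p\,\|R\|_z\|j_F\|_F .\qquad∎$$

**Lemma 3.3.** *There is an $M_0$, independent of $p$, with the following property. Let $M\ge M_0$ be an integer and $\chi=\chi_{Mp}\circ\phi_z$. For each $v\in H_z$ there is a piecewise polynomial $w\in H_z$ of degree at most $(6d+2)Mp$ with*
$$\|\nabla w\|\lesssim\|\nabla v\|,\qquad|R(\chi v-w)|\lesssim M^{-1}\|R\|_z\|\nabla v\| .$$
*The constants are independent of $M$ and $p$.*

*Proof.* Put $n=2Mp$ and $\delta=n^{-2}$. For each $K\ni z$, use as affine coordinates the barycentric coordinates $\lambda_1,\dots,\lambda_d$ of the vertices other than $z$. Let $\widehat K$ be the cube $[0,1]^d$ in these coordinates. We regard the cubes of different elements as separate domains.

On $\widehat K$ we extend $\phi_z=1-\sum\lambda_i$, $\chi$ and $r_K$ as polynomials. Likewise we extend $j_F$ to the face $\{\lambda_i=0\}$ that contains $F$. Note that $\phi_z\in[1-d,0]$ on $\widehat K\setminus K$.

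Let $\Gamma$ be the union of those facets of elements $K\ni z$ that lie on $\partial\Omega$ or do not contain $z$. Extend $v$ by zero to $\mathbb R^d$. Its trace on $\Gamma$ vanishes.

*Step 1: smoothing.* Let $V_K$ be the continuous piecewise multilinear function on the grid of width $\delta$ in $\widehat K$ with the following nodal values. At a grid point $x\in K\setminus\Gamma$, take the mean of $v$ over the ball $B(x,\delta)$. At every other grid point, take zero.

The function $V_K$ vanishes on grid cells that miss $K$. For a cell $Q$ touching $K$, let $B_Q$ be a ball of radius $\simeq\delta$ containing the $\delta$-neighbourhood of $Q$. Let $c_Q=0$ if $Q$ touches $\Gamma\cap K$; this includes the case where $Q$ has a vertex outside $K$. Otherwise let $c_Q$ be the mean of $v$ over $B_Q$.

In the first case, $B_Q$ contains a flat piece of $\Gamma$ of measure $\gtrsim\delta^{d-1}$. So the Friedrichs or Poincaré inequality gives $\|v-c_Q\|_{B_Q}\lesssim\delta\|\nabla v\|_{B_Q}$ in both cases. Every nodal value of $V_K$ on $Q$ thus differs from $c_Q$ by at most $C\delta^{1-d/2}\|\nabla v\|_{B_Q}$.

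The balls $B_Q$ have bounded overlap, and $V_K=0$ on the faces $\{\lambda_i=1\}$. Summing over $Q$, and using the multiplicative trace inequality for the last term, we obtain
$$\|V_K\|_{H^1(\widehat K)}+\delta^{-1}\|v-V_K\|_K+\delta^{-1/2}\|v-V_K\|_{\partial K}\lesssim\|\nabla v\| .\tag{3.3}$$
By construction, $V_K$ and $V_{K'}$ agree on the cube faces that extend $K\cap K'$. Also, $V_K$ vanishes on each face $\{\lambda_i=0\}$ that extends a facet in $\partial\Omega$.

*Step 2: the polynomial.* Let $W_K=\Pi^{\otimes d}V_K$, with $\Pi$ from Lemma 3.1. A linear spline $g$ of width $\delta$ satisfies $n^{-2}\|g'\|\lesssim\|g\|$. On such splines $\Pi$ is therefore bounded both in $L^2$ and in the $H^1$ seminorm. Applying it one variable at a time gives
$$\|W_K\|_{H^1(\widehat K)}\lesssim\|V_K\|_{H^1(\widehat K)}\lesssim\|\nabla v\|.\tag{3.4}$$

Since $\Pi$ preserves endpoint values, $\Pi^{\otimes d}$ commutes with restriction to faces of the cube. Hence the $W_K$ define a continuous function $W$ on $\omega_z$ that vanishes on the boundary facets containing $z$. Let $V$ be defined from the $V_K$ in the same way.

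Put $w=\chi W$. By (3.1) and (3.4), $w\in H_z$ and $\|\nabla w\|\lesssim\|\nabla v\|$. Its degree is at most $3nd+Mp+1\le(6d+2)Mp$.

*Step 3: the residual.* Lemma 3.2 and (3.3) give
$$|R(\chi(v-V))|\lesssim(p^2\delta+p\delta^{1/2})\|R\|_z\|\nabla v\|\lesssim M^{-1}\|R\|_z\|\nabla v\| .$$
For $M\ge2$, the polynomial $r_K\chi$ has degree at most $p+Mp+1\le n$. It is therefore orthogonal to $V_K-W_K$ on $\widehat K$, and
$$\int_Kr_K\chi\,(V_K-W_K)=-\int_{\widehat K\setminus K}r_K\chi\,(V_K-W_K).$$
The same identity holds for $j_F\chi$ on the cube face extending $F$. We bound the right-hand sides using (3.1), (3.2), (3.4), the trace inequality and Lemma 3.2:
$$|R(\chi(V-W))|\lesssim p^2C^pe^{-c_0Mp}\,\|R\|_z\|\nabla v\| .$$
Finally, $p^2C^pe^{-c_0Mp}\le(4Ce^{-c_0M})^p\le M^{-1}$ for all $p\ge1$ once $M$ is large. ∎

The conclusion of Lemma 3.3 is invariant under scaling.

### 3.3 Proof of Theorem 2

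Let $R(v)=a(u-u_{(\mathcal T,p)},v)$, with dual norm $\|R\|\simeq\|u-u_{(\mathcal T,p)}\|_a$. Integration by parts shows that $R$ has the form of §3.2 on each $H_z$, with degree $p_z=\max_{K\ni z}p_K$. Testing $R$ with the sum of its Riesz representatives in the spaces $H_z$ gives $\sum_z\|R\|_z^2\le(d+1)\|R\|^2$.

Choose $v\in H_0^1(\Omega)$ with $\|\nabla v\|=1$ and $R(v)=\|R\|$. Let $Iv\in H_0^1(\Omega)$ be its piecewise linear Scott–Zhang interpolant. The functions
$$\xi_z=\frac{(\phi_z-\tau)_+}{\sum_y(\phi_y-\tau)_+}$$
form a partition of unity, and the denominator is at least $1/2$. Put $\chi^z=\chi_{Mp_z}\circ\phi_z$ and $v_z=(\xi_z/\chi^z)(v-Iv)$, with $v_z=0$ where $\xi_z=0$.

By (3.1), the factor $\xi_z/\chi^z$ is bounded and has gradient $\lesssim1/\operatorname{diam}\omega_z$. Hence $v_z\in H_z$ and $\sum_z\|\nabla v_z\|^2\lesssim1$.

Let $w_z$ be given by Lemma 3.3 for $v_z$, and put $w=Iv+\sum_zw_z$. Then $\|\nabla w\|\lesssim1$ and
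$$|R(v-w)|\le\sum_z|R(\chi^zv_z-w_z)|\lesssim M^{-1}\|R\| .$$
Fix $M$ so large that $R(w)\ge\|R\|/2$, and set $L=(6d+2)M$. Then $w\in V(\mathcal T,p^\sharp)$, so
$$\|u-u_{(\mathcal T,p)}\|_a\lesssim R(w)=a(u_{(\mathcal T,p^\sharp)}-u_{(\mathcal T,p)},w)\lesssim\|u_{(\mathcal T,p^\sharp)}-u_{(\mathcal T,p)}\|_a .$$
Galerkin orthogonality now gives the theorem. ∎

## 4. Near-best meshes: proof of Theorem 3

We express the choice of a conforming hp-mesh as a minimum cut problem. Encoding closure constraints by arcs of infinite capacity is due to Picard [Pi]. Our network is infinite, but the capacities are chosen so that only a small part of it is explored.

For a budget $n\ge1$, define the positive integers
$$\operatorname{cap}(K)=\min_{1\le p\le n^{1/d}}\Big(p^d+\big\lfloor n\,e(K,p)/\varepsilon^2\big\rfloor\Big).$$
The nodes are the simplices of $\mathfrak K$, a source $s$ and a sink $t$. We regard $s$ as the parent of the elements of $\mathcal T_0$. There are three kinds of arcs:

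* an arc from the parent of $K$ to $K$, of capacity $\operatorname{cap}(K)$;
* an arc from $K$ to $t$, of capacity $1$;
* an arc from $K$ to $K'$, of infinite capacity, whenever $K\to K'$ in $\mathfrak K$.

Let $X\subset\mathfrak K$ be finite. The cut with source side $\{s\}\cup X$ has finite capacity exactly when $X$ is closed. By Lemma 2.1 we then have $X=X(\mathcal T)$ for a mesh $\mathcal T$, and the capacity is
$$\#X(\mathcal T)+\sum_{K\in\mathcal T}\operatorname{cap}(K).\tag{4.1}$$

**Algorithm $\mathrm{NEARBEST}(e,\varepsilon)$.** For $n=1,2,4,\dots$, start from the zero flow and repeat the following steps.

1. Search the residual network from $s$. Stop at the first simplex whose arc to $t$ is unused.
2. If such a simplex is found, send one unit of flow along the search path and on to $t$. If the flow value is now $3n+1$, pass to the next $n$.
3. If none is found, let $X$ be the set of simplices reached. Return the mesh $\mathcal T$ with $X(\mathcal T)=X$, with degrees attaining the minima in $\operatorname{cap}(K)$.

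*Each search is finite.* After $i$ augmentations, exactly $i$ simplices have a used arc to $t$. The search continues only from these simplices and from $s$. Every node other than $t$ has boundedly many incident arcs, so the search takes $O(i+1)$ steps.

*The output is accurate.* Suppose step 3 occurs with flow value $i\le3n$. All arcs leaving $\{s\}\cup X$ are then saturated, and no arc entering this set carries flow. So the cut has capacity $i$. In particular $X$ is closed, and $\sum_{K\in\mathcal T}\operatorname{cap}(K)\le3n$. Both $p_K^d$ and $n\,e(K,p_K)/\varepsilon^2$ are at most $\operatorname{cap}(K)$. Hence $|\mathcal D|\le3n$ and $e(\mathcal D)\le3\varepsilon^2$.

*The output is small.* If $n\ge N_*$, an optimal hp-mesh gives a cut whose capacity (4.1) is at most $n+n+n$. The value of a finitely supported flow cannot exceed this capacity, so step 3 must occur. The algorithm therefore stops with $n<2N_*$, and $|\mathcal D|\le6N_*$.

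*Cost.* For a given $n$, the searches take $O(n^2)$ steps in total and meet $O(n)$ distinct simplices. These have generation $O(n)$, because an arc changes the generation by at most one.

The neighbours of $K$ in the network are found in $O(1+\operatorname{gen}K)$ operations by descending from $\mathcal T_0$. Indeed, the simplices of $\mathcal U_g$ touching $K\in\mathcal U_g$ are children of the boundedly many simplices of $\mathcal U_{g-1}$ touching its parent.

Each capacity requires at most $n^{1/d}$ values of $e$. Summing over the dyadic budgets completes the proof. ∎

## 5. The hp algorithm: proof of Theorem 1

### 5.1 A local error functional

We need local errors that depend only on $(K,p)$ and describe conforming approximation uniformly in the degree. For $K\in\mathfrak K$, let $g(K)=\max(\operatorname{gen}K-g_0,0)$. Let $\Omega_K$ be the union of the boundedly many simplices of $\mathcal U_{g(K)}$ that touch $K$. For $v\in H^1_0(\Omega)$ define
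$$b_v(K,p)=\min_{s\in V(\mathcal U_{g(K)},p)}\|\nabla(v-s)\|_{\Omega_K}^2 .$$
This is a least squares problem with $O(p^d)$ unknowns, namely the values at the Lagrange nodes in $\Omega_K\setminus\partial\Omega$.

We write $b_v(\mathcal D)$ and $\operatorname{osc}(\mathcal D)^2$ for the sums over an hp-mesh. Distances between functions are measured in the energy norm.

**Lemma 5.1.**

*(a) Every hp-mesh $\mathcal D=(\mathcal T,p)$ satisfies $\operatorname{dist}(v,V(\mathcal T,p+1))^2\lesssim b_v(\mathcal D)$.*

*(b) There is a constant $C_1$ such that every hp-mesh $\mathcal D$ has a refinement $\mathcal D'$ with*
$$|\mathcal D'|\lesssim|\mathcal D|,\qquad\operatorname{osc}(\mathcal D')\le\operatorname{osc}(\mathcal D),\qquad b_v(\mathcal D')\le C_1\operatorname{dist}(v,V(\mathcal D))^2 .$$

*Proof.* (a) We use the partition of unity method [MB]. For each vertex $z$, choose an element $K\ni z$ of least degree, and let $s_z$ attain $b_v(K,p_K)$.

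Every element $K'\ni z$ has generation at least $g(K)$. It therefore lies in a simplex of $\mathcal U_{g(K)}$ touching $K$. Hence $\omega_z\subset\Omega_K$ and $s_z|_{K'}\in\mathbb P_{p_{K'}}$.

If $z$ is an interior vertex, add a constant to $s_z$ so that $v-s_z$ has mean zero on $\omega_z$. If $z\in\partial\Omega$, then $v-s_z$ vanishes on a boundary facet of the patch. The function $s=\sum_z\phi_zs_z$ belongs to $V(\mathcal T,p+1)$. The Poincaré and Friedrichs inequalities give
$$\|\nabla(v-s)\|^2\lesssim\sum_z\|\nabla(\phi_z(v-s_z))\|^2\lesssim\sum_z\|\nabla(v-s_z)\|_{\omega_z}^2\le(d+1)\,b_v(\mathcal D).$$

(b) Let $\mathcal T'$ be given by Lemma 2.2 with $j=2g_0$. For $K'\in\mathcal T'$ with ancestor $K\in\mathcal T$, let $p'_{K'}$ be the largest degree of an element of $\mathcal T$ touching $K$. The bounds on size and oscillation follow at once.

Let $S\in\mathcal U_{g(K')}$ touch $K'$ at a point $x$. The elements of $\mathcal T$ containing $x$ have generation at most $\operatorname{gen}K+g_0\le g(K')$. Hence $S$ is not subdivided in $\mathcal T$, and it lies in one of those elements.

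Consequently $\Omega_{K'}$ lies in the union of the elements touching $K$, so the sets $\Omega_{K'}$ have bounded overlap. Moreover, every $s\in V(\mathcal D)$ agrees on $\Omega_{K'}$ with its Lagrange interpolant in $V(\mathcal U_{g(K')},p'_{K'})$. Thus
$$b_v(\mathcal D')\le\sum_{K'}\|\nabla(v-s)\|_{\Omega_{K'}}^2\lesssim\|v-s\|_a^2 .\qquad∎$$

### 5.2 The algorithm

Put $C_2=(4C_1+1)^{1/2}$. The parameters $\kappa\ge1$ and $J\in\mathbb N$ are fixed below and depend only on $\mathcal T_0$ and $A$.

**Algorithm.** Set $\mathcal D_0=(\mathcal T_0,1)$ and compute $u_0=u_{\mathcal D_0}$. For $k=0,1,2,\dots$:

1. Define $e_k(K,p)=b_{u_k}(K,p)+\kappa^2\operatorname{osc}(K,p)^2$ and compute $(\mathcal T,p)=\mathrm{NEARBEST}(e_k,C_2\varepsilon_k)$.
2. Starting from the degrees $p+1$, apply the enrichment $\sharp$ exactly $J$ times. Call the resulting hp-mesh $\mathcal D_{k+1}$.
3. Compute $u_{k+1}=u_{\mathcal D_{k+1}}$.

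Selecting a mesh by approximating a solution from an enriched space is also the idea behind the heuristic method of [DRD].

*Accuracy.* Assume inductively that $\mathcal E(\mathcal D_k)\le\varepsilon_k$. Take an hp-mesh $\mathcal D$ with $\mathcal E(\mathcal D)\le\varepsilon_k/\kappa$ and $|\mathcal D|=N(\varepsilon_k/\kappa)$. Then $\operatorname{dist}(u_k,V(\mathcal D))\le2\varepsilon_k$, so the refinement in Lemma 5.1(b) satisfies $e_k(\mathcal D')\le C_2^2\varepsilon_k^2$. By Theorem 3, step 1 terminates with
$$e_k(\mathcal T,p)\le3C_2^2\varepsilon_k^2,\qquad|(\mathcal T,p)|\lesssim N(\varepsilon_k/\kappa).\tag{5.1}$$

Let $\tilde f$ be the elementwise $L^2$ projection of $f$ onto $\mathbb P_{p_K-1}$, and let $\tilde u$ be the exact solution with load $\tilde f$. The standard estimate $\min_{q\in\mathbb P_{p-1}}\|v-q\|_K\lesssim h_Kp^{-1}\|\nabla v\|_K$ and (5.1) give
$$\|u-\tilde u\|_a\lesssim\operatorname{osc}(\mathcal T,p)\lesssim\varepsilon_k/\kappa .$$
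Lemma 5.1(a), applied to $u_k$, and the triangle inequality now give $\operatorname{dist}(\tilde u,V(\mathcal T,p+1))\lesssim\varepsilon_k$. Applying Theorem 2 to $\tilde u$ a total of $J$ times gives $\operatorname{dist}(\tilde u,V(\mathcal D_{k+1}))\lesssim\rho^J\varepsilon_k$.

The Galerkin solution is the best approximation, and enrichment does not increase oscillation. Therefore
$$\mathcal E(\mathcal D_{k+1})\le C_3(\kappa^{-1}+\rho^J)\,\varepsilon_k,$$
with $C_3$ independent of $\kappa$ and $J$. Fix these parameters so that $C_3(\kappa^{-1}+\rho^J)\le\frac12$. This closes the induction.

*Size.* Each element touches boundedly many others, so one enrichment multiplies the size by at most a constant. By (5.1), $|\mathcal D_{k+1}|\lesssim N(c\,\varepsilon_{k+1})$ with $c=2/\kappa$. The bound for $\mathcal D_0$ is trivial.

*Work.* Put $N=N(c\,\varepsilon_{k+1})$. Both $\mathcal D_k$ and $\mathcal D_{k+1}$ have size $O(N)$. Step 1 requires $O(N^{1+1/d})$ values of $e_k$, each with $p^d$ and $\operatorname{gen}K$ of order at most $N$.

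Two simplices of $\mathfrak K$ are either nested or have disjoint interiors. So the least squares problem for $b_{u_k}(K,p)$ is assembled by integrating polynomials of degree $O(N^{1/d})$ over $O(N)$ simplices. The oscillation is computed from the given integrals of $f$. All linear systems, including the Galerkin system, have $O(N)$ unknowns. The work is therefore polynomial in $N$. ∎

## 6. Instance optimality without coarsening

### 6.1 A counting lemma

The classical analysis bounds the cost of each step by the size of an entire comparison mesh. We bound it by the part of the comparison mesh that the algorithm is about to create. The argument was suggested by the analysis of orthogonal matching pursuit in [Zh, CDD], which counts the elements of an optimal support that have been found.

**Lemma 6.1.** *Let $\mathbb X$ be a family of finite sets that is closed under intersection. Let $\Phi:\mathbb X\to[0,\infty)$ satisfy $\inf\Phi=0$ and*
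$$\Phi(X\cap Y)\le\Phi(X)+\Phi(Y).\tag{6.1}$$
*Let $X_0\subset X_1\subset\cdots$ belong to $\mathbb X$, and let $\Delta_k\ge\Phi(X_k)$ be nonincreasing. Suppose there are numbers $m_k$, $B>0$ and $\beta\in(0,1)$ such that*
$$1\le m_k\le B\,\#(Y\setminus X_k)\Big(1-\frac{\Delta_{k+1}}{\Delta_k}\Big)\tag{6.2}$$
*whenever $\Delta_k>0$, $Y\in\mathbb X$ and $\Phi(Y)\le2\beta\Delta_k$. If $\Delta_n>0$ and $X_*\in\mathbb X$ satisfies $\Phi(X_*)\le\beta\Delta_n$, then*
$$\sum_{k=0}^nm_k\le B\big(1+\ln(1/\beta)\big)\,\#X_* .$$

*Proof.* First, $\Delta_k\to0$. Otherwise a single $Y$ would be admissible in (6.2) for all $k$, and this forces geometric decay.

For $k\le n$, let $\ell(k)$ be the first index with $\Delta_{\ell(k)}\le\beta\Delta_k$. By (6.1), the set $Y=X_*\cap X_{\ell(k)}$ is admissible in (6.2). Hence
$$\sum_{k=0}^nm_k\le B\sum_{x\in X_*}\ \sum_{k\le n:\ x\in X_{\ell(k)}\setminus X_k}\Big(1-\frac{\Delta_{k+1}}{\Delta_k}\Big).$$

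Fix an $x$ whose inner sum is not empty, and let $i$ be the index with $x\in X_{i+1}\setminus X_i$. Every $k$ in that sum satisfies $k\le i<\ell(k)$. If $k_0$ is the smallest such $k$, then $\Delta_i>\beta\Delta_{k_0}$. Since $1-t\le\ln(1/t)$, the inner sum is at most
$$1+\sum_{k=k_0}^{i-1}\ln\frac{\Delta_k}{\Delta_{k+1}}\le1+\ln\frac1\beta .\qquad∎$$

If an algorithm stops with zero error, we continue its sequence as a constant one.

Call a family of matrices on $\ell^2$ spaces *compressible* if it is uniformly bounded and has the following property. For every $\delta>0$ there is a $C_\delta$ such that each member is within $\delta$, in operator norm, of a matrix with at most $C_\delta$ nonzero entries per column.

Sums and products of compressible families are compressible. Suppose the members $G$ of a compressible family are self-adjoint, with spectrum in a fixed set $\{0\}\cup[c,C]$, $c>0$. Then their pseudoinverses $G^+$ are also compressible, since by the Weierstrass theorem they are uniformly approximated by polynomials in $G$.

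### 6.2 Proof of Theorem 5

Let $\mathbf u$ and $\mathbf A$ be the solution vector and stiffness matrix in the $H^1$-normalized Fourier basis. Approximating $\nu$ and $\sigma$ uniformly by trigonometric polynomials shows that $\mathbf A$ is a norm limit of banded matrices.

Let $\mathbb X$ consist of all finite subsets of $\mathbb Z^d$, and put $\Phi(X)=\sum_{j\notin X}|\mathbf u_j|^2$. This satisfies (6.1). Take $X_k=\Lambda_k$ and $m_k=\#(\Lambda_{k+1}\setminus\Lambda_k)$. Let $\Delta_k$ be the squared energy error, multiplied by a constant so that $\Delta_k\ge\Phi(\Lambda_k)$. The contraction theorem for ADFOUR [CNV, §3.1] states that $\Delta_{k+1}\le q\Delta_k$, with $q<1$ depending only on $\theta,\nu,\sigma$.

Let $P$ be the coordinate projection onto $\Lambda_k$. The residual vector satisfies $|\mathbf r_k|^2\simeq\Delta_k$, and
$$\mathbf r_k=\mathbf A\big(I-(P\mathbf AP)^+\mathbf A\big)\,(I-P)\mathbf u .$$
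The matrices multiplying $(I-P)\mathbf u$ form a compressible family.

Suppose $\Phi(Y)\le2\beta\Delta_k$. Then $(I-P)\mathbf u$ is within $(2\beta\Delta_k)^{1/2}$ of its restriction to $Y\setminus\Lambda_k$. So $\mathbf r_k$ is within $C(\delta+\sqrt\beta)|\mathbf r_k|$ of a vector with at most $C_\delta\#(Y\setminus\Lambda_k)$ nonzero entries.

Choose $\delta$ and $\beta$ with $C(\delta+\sqrt\beta)\le\sqrt{1-\theta^2}$. The support of that vector then satisfies the marking criterion, and minimality gives $m_k\le C_\delta\#(Y\setminus\Lambda_k)$. Together with the contraction, this proves (6.2). Lemma 6.1, with $X_*$ the support of a best $N$-term approximation, gives the theorem. ∎

### 6.3 Local errors and concentration of the estimator

We return to finite elements of a fixed degree $p$. Put
$$e(K)=\min_{q\in\mathbb P_p}\|\nabla(u-q)\|_K^2+\operatorname{osc}(K,p)^2,\qquad e(\mathcal S)=\sum_{K\in\mathcal S}e(K).$$
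The sum of $e$ over non-overlapping descendants of $K$ is at most $e(K)$. Let $\mathcal N(K)$ be the set of elements of $\mathcal T$ touching $K$. Veeser's localization [Ve] provides a $v\in V_{\mathcal T}$ with
$$h_K^{-2}\|u-v\|_K^2+\|\nabla(u-v)\|_K^2\lesssim e(\mathcal N(K))\qquad(K\in\mathcal T).\tag{6.3}$$

We recall the argument. Let $q_K$ be the local minimizer with the same mean as $u$ on $K$. Then $\|u-q_K\|_{\partial K}^2\lesssim h_Ke(K)$. Hence $|q_K-q_{K'}|^2\lesssim h_K^{2-d}(e(K)+e(K'))$ on a common facet, and $|q_K|^2\lesssim h_K^{2-d}e(K)$ on a boundary facet. At each interior Lagrange node, give $v$ the value of one adjacent $q_K$. Chaining through the facets around each node proves (6.3).

We also use the standard residual estimates [Vf, CKNS]:
$$\mathcal E(\mathcal T)\simeq\eta_{\mathcal T},\qquad\eta(y;K)^2\lesssim\sum_{K'\in\mathcal N(K)}\Big(\|\nabla(u-y)\|_{K'}^2+\operatorname{osc}(K',p)^2\Big)\quad(y\in V_{\mathcal T}).\tag{6.4}$$
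In particular, $e(\mathcal T)\simeq\mathcal E(\mathcal T)^2\simeq\eta_{\mathcal T}^2$.

The next lemma is a form of *estimator concentration*. Diening and Storn [DS] introduced this property and proved it for the Poisson problem, using fractional Sobolev stability. We give a different proof, using a multilevel frame of the type studied in [CNX].

**Lemma 6.2.** *For each $\delta\in(0,1)$ there is a $C_\delta$ with the following property. For every mesh $\mathcal T$ and every $\mathcal S\subset\mathcal T$, there is an $\mathcal S'\subset\mathcal T$ with*
$$\#\mathcal S'\le C_\delta\#\mathcal S,\qquad\eta_{\mathcal T}(\mathcal T\setminus\mathcal S')^2\lesssim\delta^2e(\mathcal T)+e(\mathcal T\setminus\mathcal S).$$
*The hidden constant does not depend on $\delta$.*

*Proof. Step 1: a frame for $V_{\mathcal T}$.* Define the *level* of $K$ as $\lceil\operatorname{gen}K/d\rceil$. Let $\mathcal T^l$ be the mesh with $X(\mathcal T^l)=X(\mathcal T)\cap X(\mathcal U_{ld})$.

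Take the nodal basis functions $\psi_\lambda$ of $V_{\mathcal T^l}$ whose nodes lie in an element of $\mathcal T^l$ of level $l$. Assign them level $l$, and normalize them by $\|\psi_\lambda\|=2^{-l}$. Their supports consist of boundedly many elements of $\mathcal T^l$, of size $\simeq2^{-l}$.

For a coefficient vector $c=(c_l)_{l\ge0}$, let $\Psi_lc$ be the combination of the level $l$ functions with coefficients $c_l$, and put $\Psi c=\sum_l\Psi_lc\in V_{\mathcal T}$. Then
$$\|\nabla\Psi_lc\|\lesssim2^l\|\Psi_lc\|\simeq|c_l| .$$

We claim that every $y\in V_{\mathcal T}$ equals $\Psi c$ for some $c$ with $|c|\lesssim\|\nabla y\|$. Let $Q_l$ be the $L^2$ projection onto $V(\mathcal U_{ld},1)$. The classical multilevel estimate [BY, Os] states that
$$\sum_{l\ge0}4^l\|y-Q_ly\|^2\lesssim\|\nabla y\|^2\qquad(y\in H_0^1(\Omega)).$$
Define $y_l\in V_{\mathcal T^l}$ by taking the value of $y$ at nodes lying in an element of $\mathcal T\cap\mathcal T^l$, and the value of $Q_ly$ at the other nodes.

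On elements of $\mathcal T\cap\mathcal T^l$ we have $y_l=y$. The other elements of $\mathcal T^l$ belong to $\mathcal U_{ld}$. On them, each nonzero nodal value of $y_l-Q_ly$ is a value of $y-Q_ly$ on a touching simplex of $\mathcal U_{ld}$ where $y$ is a polynomial. Scaling gives $\|y-y_l\|\lesssim\|y-Q_ly\|$.

Set $y_{-1}=0$. The difference $y_l-y_{l-1}$ vanishes on the elements of $\mathcal T^l$ of level below $l$, so it has the form $\Psi_lc$. Also $y_l=y$ for large $l$. The multilevel estimate proves the claim.

*Step 2: two compressible families.* Let $y\in V(\mathcal U_{ld},p)$ and $\varphi\in H^1_0(\Omega)$. Elementwise integration by parts, inverse estimates and the multiplicative trace inequality give
$$|a(y,\varphi)|\lesssim\|\nabla y\|\big(2^l\|\varphi\|+2^{l/2}\|\varphi\|^{1/2}\|\nabla\varphi\|^{1/2}\big).$$
Consequently, for $j\ge l$,
$$|a(y,\varphi)|\lesssim2^{-(j-l)/2}\|\nabla y\|\big(\|\nabla\varphi\|+2^j\|\varphi\|\big).\tag{6.5}$$
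For $j<l$ this bound holds by Cauchy–Schwarz.

Let $G=(a(\psi_\lambda,\psi_{\lambda'}))$. By (6.5), its block between levels $l$ and $j$ has norm $\lesssim2^{-|j-l|/2}$. Dropping the blocks with $|j-l|>r$ changes $G$ by $O(2^{-r/2})$ and leaves at most $C_r$ nonzero entries per column. So the matrices $G$ form a compressible family, and $\|\Psi c\|_a\lesssim|c|$. By Step 1, their nonzero eigenvalues are uniformly bounded below. Hence the matrices $G^+$ are compressible too.

Let $v$ satisfy (6.3) and put $w=u-v$. Give each vertex $z$ of $\mathcal T$ the level $j(z)$ of an element containing it. Define
$$\alpha_z=\|\nabla(\phi_zw)\|+2^{j(z)}\|\phi_zw\|,\qquad H_{\lambda z}=a(\phi_zw,\psi_\lambda)/\alpha_z,$$
with $H_{\lambda z}=0$ if $\alpha_z=0$.

By (6.5) and the bounded overlap of patches, the block of $H$ with row level $l$ and column level $j$ has norm $\lesssim2^{-(j-l)/2}$. This block vanishes for $j<l-C$, because the elements of $\mathcal T$ inside $\operatorname{supp}\psi_\lambda$ have size $\lesssim2^{-l}$. Each column has boundedly many nonzero entries in each block. So the matrices $H$ are compressible as well.

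*Step 3: sparse approximation of $u_{\mathcal T}-v$.* We have $a(u_{\mathcal T}-v,\psi_\lambda)=a(w,\psi_\lambda)=(H\alpha)_\lambda$. Hence
$$u_{\mathcal T}-v=\Psi c,\qquad c=G^+H\alpha .$$
By (6.3), $\alpha_z^2\lesssim\sum_{K\ni z}e(\mathcal N(K))$. Thus $|\alpha|^2\lesssim e(\mathcal T)$. Moreover, after removing $O(\#\mathcal S)$ entries, the remainder of $\alpha$ has squared norm $\lesssim e(\mathcal T\setminus\mathcal S)$.

Since $G^+H$ is compressible, there is a vector $c'$ with at most $C_\delta\#\mathcal S$ nonzero entries such that
$$|c'|^2\lesssim e(\mathcal T),\qquad|c-c'|^2\lesssim\delta^2e(\mathcal T)+e(\mathcal T\setminus\mathcal S).\tag{6.6}$$

*Step 4: the set $\mathcal S'$.* Choose an integer $r$ with $2^{-r}\le\delta^2$. Let $\mathcal S'$ consist of the following elements:

* those within two layers of touching elements from $\mathcal S$;
* for each $\lambda$ of level $l$ with $c'_\lambda\ne0$, those of level at most $l+r$ that touch $\operatorname{supp}\psi_\lambda$.

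By shape regularity, $\#\mathcal S'\le C_\delta\#\mathcal S$ after enlarging $C_\delta$.

Let $\zeta(y;K)$ be the indicator $\eta(y;K)$ with $f$ replaced by zero. Then
$$\eta(u_{\mathcal T};K)\le\eta(v;K)+\zeta(\Psi(c-c');K)+\zeta(\Psi c';K).$$
We square and sum over $K\notin\mathcal S'$. By (6.3) and (6.4), the first term contributes $\lesssim e(\mathcal T\setminus\mathcal S)$. By inverse estimates, the second contributes $\lesssim|c-c'|^2$.

For the third term, note that $\Psi_lc'$ is a piecewise polynomial on $\mathcal U_{ld}$. Its flux jumps only across facets of that mesh. Inverse estimates on $\mathcal U_{ld}$ therefore give, for $j\ge l$,
$$\sum_{K\in\mathcal T\text{ of level }j}\zeta(\Psi_lc';K)^2\lesssim2^{-(j-l)}|c'_l|^2 .$$
On an element $K\notin\mathcal S'$ of level $j$, only the levels $l<j-r$ contribute. Young's convolution inequality gives
$$\sum_{K\notin\mathcal S'}\zeta(\Psi c';K)^2\lesssim\sum_j\Big(\sum_{l<j-r}2^{-(j-l)/2}|c_l'|\Big)^2\lesssim2^{-r}|c'|^2 .$$
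Together with (6.6), this proves the lemma. ∎

### 6.4 Proof of Theorem 4

Let $\mathbb X$ consist of the sets $X(\mathcal T)$, and put $\Phi(X(\mathcal T))=e(\mathcal T)$. By Lemma 2.1, $\mathbb X$ is closed under intersection. Every element of the mesh belonging to $X(\mathcal T)\cap X(\mathcal T')$ is an element of $\mathcal T$ or of $\mathcal T'$, which gives (6.1). Uniform refinement shows that $\inf\Phi=0$. Take $X_k=X(\mathcal T_k)$ and $m_k=\#\mathcal M_k$.

For both loops there are known quantities $\Delta_k$ with
$$\Delta_k\simeq\eta_k^2,\qquad\Delta_k-\Delta_{k+1}\gtrsim\eta_k(\mathcal M_k)^2.\tag{6.7}$$

For (D), take $\Delta_k=\|u-u_{\mathcal T_k}\|_a^2+\gamma_0\eta_k^2$. For every $\theta\in(0,1)$ and a suitable $\gamma_0>0$, this quantity contracts by a fixed factor in each step [CKNS, Theorem 4.1].

For (M), take $\Delta_k=\mathcal E(\mathcal T_k)^2$. Under the interior-node property, discrete efficiency [MNS, St07] states that
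$$\eta_k(\mathcal M_k)^2\lesssim\|u_{\mathcal T_{k+1}}-u_{\mathcal T_k}\|_a^2+\sum_{K\in\mathcal T_k\setminus\mathcal T_{k+1}}\operatorname{osc}(K,p)^2 .$$
Bisection reduces the squared oscillation by at least the factor $2^{-2/d}$. Together with Galerkin orthogonality, this gives (6.7).

Multiply $\Delta_k$ by a constant so that $\Delta_k\ge\Phi(X_k)$. It remains to verify (6.2).

Let $Y=X(\mathcal T')$ satisfy $\Phi(Y)\le2\beta\Delta_k$, and put $\mathcal S=\mathcal T_k\cap Y\subset Y\setminus X_k$. Every element of $\mathcal T_k\setminus\mathcal S$ lies in an element of $\mathcal T'$, so $e(\mathcal T_k\setminus\mathcal S)\le\Phi(Y)$. Lemma 6.2 gives a set $\mathcal S'$ with
$$\#\mathcal S'\le C_\delta\,\#(Y\setminus X_k),\qquad\eta_k(\mathcal T_k\setminus\mathcal S')^2\lesssim(\delta^2+\beta)\,\eta_k^2 .$$
Fix $\delta$ and $\beta$ so small that $\eta_k(\mathcal S')\ge\theta\eta_k$, where we take $\theta=1/2$ in case (M).

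In case (D), near-minimality gives $m_k\lesssim\#\mathcal S'$, and $\eta_k(\mathcal M_k)\ge\theta\eta_k$. In case (M), every marked element satisfies $\eta_k(K)^2\ge\mu^2\eta_k^2/(4\#\mathcal S')$. In both cases, (6.7) yields
$$m_k\lesssim\#\mathcal S'\,\frac{\eta_k(\mathcal M_k)^2}{\eta_k^2}\lesssim\#(Y\setminus X_k)\Big(1-\frac{\Delta_{k+1}}{\Delta_k}\Big).$$
This is (6.2).

Finally, let $\mathcal E(\mathcal T)\le c\,\mathcal E(\mathcal T_n)$. For small $c$ this implies $\Phi(X(\mathcal T))\le\beta\Delta_n$. Lemma 6.1 and (B3) give
$$\#\mathcal T_{n+1}-\#\mathcal T_0\lesssim\sum_{k\le n}m_k\lesssim\#\mathcal T-\#\mathcal T_0 .\qquad∎$$

## 7. hp methods need coarsening: proof of Proposition 6

We use a solution that looks like one polynomial of high degree at a coarse tolerance, but is in fact a spline of low degree.

Let $r\ge4$ and $\varphi(t)=t-t^r$. Let $\varphi_m$ be the piecewise cubic Hermite interpolant of $\varphi$ on the grid of width $2^{-m}$, $m\ge1$. Put
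$$g(x)=\prod_{i=1}^d\varphi(x_i),\qquad u(x)=\prod_{i=1}^d\varphi_m(x_i),\qquad f=-\Delta u .$$
Then $u\in H^2\cap H_0^1$, and $u\to g$ in $H^2$ as $m\to\infty$. Suppose that a sequence as in the proposition exists for this $f$.

*A coarse tolerance forces high degrees.* Let $n_r=|(\mathcal T_0,dr)|$. There are finitely many hp-meshes of size at most $Cn_r$. Among them, consider those having an element of degree below $r$. The distance from $g$ to each of their spaces is at least some $2\varepsilon>0$ that does not depend on $m$.

For large $m$ we have $\|u-g\|_a<\varepsilon$ and $\mathcal E(\mathcal T_0,dr)\le\varepsilon/C$. The member of the sequence for this $\varepsilon$ therefore has size at most $Cn_r$, and all its degrees are at least $r$. The same lower bound on the degrees holds for all later members.

*A fine tolerance forces many elements.* The mesh $\mathcal U_{md}$ subdivides the grid cubes, so $\mathcal E(\mathcal U_{md},3d)=0$. Hence $N(\varepsilon')\le C_d2^{md}$ for all $\varepsilon'>0$, where $C_d=d!\,(3d)^d$. Only finitely many hp-meshes have size at most $CC_d2^{md}$. Letting $\varepsilon'\to0$, we find a member $\mathcal D$ of at most this size with $u\in V(\mathcal D)$.

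The cubics of $\varphi_m$ on adjacent intervals are different. Otherwise $\varphi$ minus a cubic would have three double zeros, although $\varphi''''$ has no zero in $(0,1)$. None of these cubics is zero. So $u$ is not a polynomial on any open set crossing a grid hyperplane, and $\mathcal D$ has at least $2^{md}$ elements.

For large $m$ this number exceeds $Cn_r$, so $\mathcal D$ comes after the member found first. Thus
$$r^d2^{md}\le|\mathcal D|\le CC_d2^{md}.$$
Choosing $r^d>CC_d$ at the outset gives a contradiction. ∎
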